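\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{warning}[theorem]{Warning}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\colim}{colim}
\numberwithin{equation}{section}

\begin{document}

\title{A global product formula for Euler characteristic\\ and homotopy cardinality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Baez asked for a single invariant specializing to the Euler characteristic of finite complexes and to the homotopy cardinality of $\pi$-finite spaces. No such invariant is additive in homotopy pushouts, so earlier answers recover the homotopy cardinality only for spaces with torsion at one prime. We give a positive answer for all $\pi$-finite spaces, with multiplicativity in place of additivity. On the class generated under fibrations by finite complexes and $\pi$-finite spaces, there is a unique rational-valued invariant which extends both notions, respects disjoint unions, and is multiplicative in every fiber sequence with connected base. It is given by a product, over all primes, of limits of Morava K-theory Euler characteristics.
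\end{abstract}

\section{Introduction}
\subsection{The problem}
\noindent There are two familiar ways to count the points of a homotopy type. A finite CW complex has an Euler characteristic, which obeys three rules:
\begin{enumerate}
\item $\chi(\ast)=1$ and $\chi(X\sqcup Y)=\chi(X)+\chi(Y)$;
\item $\chi(X_1\cup^h_{X_0}X_2)=\chi(X_1)+\chi(X_2)-\chi(X_0)$;
\item $\chi(X)=\chi(F)\chi(B)$ for a fiber sequence $F\to X\to B$ with $B$ connected.
\end{enumerate}

\noindent A space is \emph{$\pi$-finite} if it has finitely many components, and its homotopy groups are finite and vanish in high degrees. It is \emph{$p$-finite} if moreover the groups $\pi_i$, $i\geq1$, are $p$-groups. A $\pi$-finite space has a \emph{homotopy cardinality} \cite{BD}
$$|X|=\sum_{x\in\pi_0X}\ \prod_{i\geq1}|\pi_i(X,x)|^{(-1)^i},$$
which is the only invariant of such spaces satisfying (1) and (3).

\begin{question}[Baez \cite{Baez}]
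Are the Euler characteristic and the homotopy cardinality special cases of one well-behaved invariant?
\end{question}

\noindent Berman \cite{Berman} and Yanovski \cite{Yanovski} take `well-behaved' to include (2). The answer is then negative, as Schlank and Yanovski observed (see \cite{Berman}). For instance, $K(\Z/2,2)\vee K(\Z/3,2)\simeq K(\Z/6,2)$ would give $2+3-1=6$. One must therefore give up on $\pi$-finite spaces with torsion at two primes.

But the rules which the two invariants share are (1) and (3), and we can ask whether these remain consistent when the two kinds of space are mixed. For groups having a finite index subgroup with a finite classifying space, this is the content of Wall's rational Euler characteristic \cite{Wall}. In general, a space may be assembled from finite and $\pi$-finite layers in many unrelated ways, and the $\pi$-finite layers need not disappear in any covering space.

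\subsection{Results}
\noindent We prove that (1) and (3) are consistent. Say that a class of spaces is \emph{closed under fibrations} if it contains $X$ whenever it contains the base and all the homotopy fibers of some map $X\to B$.

\begin{definition}
The \emph{polyfinite} spaces form the smallest class which contains the finite CW complexes and the $\pi$-finite spaces and is closed under fibrations.
\end{definition}

\noindent Components and finite disjoint unions of polyfinite spaces are polyfinite. There is no condition on the primes involved, on fundamental groups, or on monodromy.

\begin{theorem}\label{Thm1}
The Euler characteristic of finite CW complexes extends uniquely to a homotopy invariant $\chi$ of polyfinite spaces, with values in $\Q$, satisfying (1) and (3). On every $\pi$-finite space, $\chi$ is the homotopy cardinality. If a group $\Pi$ has a finite index subgroup with a finite classifying space, then $\chi(B\Pi)$ is Wall's Euler characteristic.
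\end{theorem}

\begin{remark}\label{Sharp}
The obvious strengthenings are false. The wedge above rules out (2). The class cannot be closed under taking fibers: $\Omega S^2\simeq S^1\times\Omega S^3$ double covers itself, which forces $\chi(\Omega S^2)=0$, while the path fibration forces $\chi(\Omega S^2)=\frac12$. Nor can it be closed under passing to the base, because of $S^1\to\ast\to\mathbb{CP}^\infty$.
\end{remark}

\noindent To prove the theorem we give a formula for $\chi(X)$ which does not refer to the way $X$ was built. To a prime $p$ we attach an auxiliary prime
$$\ell=2\ \text{ if $p$ is odd},\qquad \ell=7\ \text{ if $p=2$}.$$
Let $\chi_{K(n)}$ be the Euler characteristic in Morava K-theory of height $n$ at $p$. Following Yanovski, we extrapolate to height $-1$ by setting
$$e_p(X)=\lim_{j\to\infty}\chi_{K(j!-1)}(X)\in\Q_\ell$$
when this makes sense. Let $e_0(X)$ be the Euler characteristic in rational cohomology. Finally, call $Y$ \emph{reduced} if $\Map_\ast(\Sigma B\Z/2,Y)$ is contractible for every choice of basepoint. A \emph{cover} of a connected space will always mean a connected covering space of finite degree.

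\begin{theorem}\label{Thm2}
A connected polyfinite space $X$ lies in a fiber sequence $K\to X\to Y$, unique up to equivalence, with $K$ simply connected and $2$-finite and $Y$ connected and reduced. For every sufficiently deep cover $Y'\to Y$, the numbers $e_p(Y')$ exist, are rational, and equal $e_0(Y')$ for almost all $p$. If $d$ is the degree of the cover, then
$$\chi(X)=\frac{|K|}{d}\cdot e_0(Y')\prod_{p}\frac{e_p(Y')}{e_0(Y')},$$
where the right side is read as $0$ if $e_0(Y')=0$.
\end{theorem}

\begin{example}
Let $X$ be the fiber of a generator $S^2\to K(\Z/6,2)$. It is simply connected, so Wall's method says nothing about it. Here $Y'=X$, and $(e_0,e_2,e_3)=(2,1,\frac23)$. None of these numbers is the value $\frac13$ demanded by the fiber sequence $B\Z/6\to X\to S^2$, but the product $2\cdot\frac12\cdot\frac13$ is.
\end{example}

\noindent The main difficulty is that the monodromy of a fibration need not respect any given decomposition of its fiber, so we cannot argue by induction on the fiber. Instead we prove a statement about the base which holds for \emph{all} coefficient systems at once.

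In Section 2 we study an arbitrary local system of finite modules over Morava E-theory on $K(\Z/p,k)$. We show that the Euler characteristic of its cohomology satisfies a congruence governed by $\GL_{n+1}(\F_p)$, although only $\GL_n$ visibly acts at height $n$. This is the heart of the paper. In Section 3 we let $n$ tend to $-1$ and obtain multiplicativity for $e_p$. In Section 4 we combine the primes, and use Miller's theorem to deal with $2$-torsion in high degrees.

\subsection{Attribution and related work}
\noindent The closest earlier result is Yanovski's \cite{Yanovski}. For odd $p$, he constructs $e_p$ on finite colimits of $p$-finite spaces, proves that it satisfies (2) and respects Cartesian products, and leaves its behavior under homotopy quotients open. The idea of $\ell$-adic extrapolation is his, and Lemma \ref{Orbits} adapts his use of diagonal $\ell$-groups. From Berman \cite{Berman} we take the idea of applying the Sullivan conjecture to this problem. Yanovski reports a mistake in that preprint, and we use none of its results.

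Our tools are the character theory of Hopkins--Kuhn--Ravenel \cite{HKR}, Lurie \cite{Lurie} and Ben-Moshe \cite{BM}, and the ambidexterity theorem of Hopkins--Lurie \cite{HL}. The trace identity in Lemma \ref{Trace} is a form of the induced character formula of Carmeli--Cnossen--Ramzi--Yanovski \cite{CCRY}. The version we need is attributed in \cite{BM} to their forthcoming work, so we include a proof. Lemma \ref{Average} was suggested by the modular invariance of higher characters (compare \cite{GK}). Finite group actions on finite modules at height one are studied by Treumann and Mathew \cite{Treumann}.

Chromatic Euler characteristics of groups and orbispaces at a fixed height are developed in \cite{LPS} and \cite{HP}; at positive height they do not satisfy (3). Klein, Malkiewich and Ramzi \cite{KMR} prove (3) for finitely dominated spaces.

\section{Local systems in Morava E-theory}
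\subsection{The congruence}
\noindent Fix a prime $p$ and a height $n\geq1$, and put $m=n+1$. Let $E$ be a Morava E-theory of height $n$ with finite residue field, and let $\cK=\Frac(E^0)$. We regard homotopy groups of $E$-modules as $\Z/2$-graded. Dimensions and traces of graded objects are always `even minus odd'.

An $E$-module $N$ is \emph{finite} if $\pi_\ast N$ is finitely generated over $E^0$. The finite modules are exactly the dualizable objects among $K(n)$-local $E$-modules \cite[Proposition 10.11]{Mathew}. They are also the finite cell modules, since $E^0$ is regular local. Their categorical traces can be computed on $\cK\otimes\pi_\ast N$. In particular
$$\dim N=\dim_{\cK}(\cK\otimes\pi_\ast N)\in\Z.$$
This integer counts cells with signs, so it can also be computed over the residue field. Hence $\dim E^X=\chi_{K(n)}(X)$ whenever $E^X$ is finite.

A \emph{finite local system} $M$ on a space $X$ is a functor from $X$ to the $\infty$-category of finite $E$-modules. We write $\Gamma(X,M)=\lim_XM$. When $X$ is connected, $\dim M$ is the dimension of a stalk.

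\begin{proposition}\label{Cong}
Let $k\geq1$ and let $M$ be a finite local system on $B=K(\Z/p,k)$. There are integers $a_O$, indexed by the nonzero orbits $O$ of $\GL_m(\F_p)$ on $\bigwedge^k\F_p^m$, such that
$$p^{\binom{n}{k-1}}\dim\Gamma(B,M)=\dim M+\frac1{p-1}\sum_Oa_O|O|.$$
\end{proposition}

\noindent The proof occupies the rest of this section.

\subsection{Characters}
\noindent We use two known theorems. The first is ambidexterity \cite{HL}: for a diagram of $K(n)$-local $E$-modules indexed by a $\pi$-finite space $B$, the norm map from the colimit to the limit is an equivalence. A family of maps $U\to V$ indexed by $B$ therefore has an integral, the composite
$$U\to\lim\nolimits_BU\to\lim\nolimits_BV\simeq\colim_BV\to V.$$
Integrals can be formed in families, commute with composition and tensor products, and satisfy Fubini's theorem. Also, tensor products preserve $\pi$-finite limits. See \cite[\S4]{HL} and \cite[\S\S2--3]{CSY}.

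The second is character theory. Let $T^n$ be the $n$-torus. There is a field $C\supseteq\cK$ and, for every $p$-finite $Z$ and $\gamma\in[T^n,Z]$, an $E^0$-algebra map $E^0(Z)\to C$, written $y\mapsto y(\gamma)$. These maps are natural in $Z$, and
\begin{equation}\label{Int}
\int_Zy=\sum_{\gamma\in[T^n,Z]}|\Map(T^n,Z)_\gamma|\;y(\gamma),
\end{equation}
where the subscript denotes a component. This is the case $t=0$ of \cite[Theorem 1]{BM}; see also \cite[\S7.4]{Lurie}. For a finite abelian $p$-group $H$, these maps identify $C\otimes_{E^0}E^0(BH)$ with the ring of functions $H^n\to C$ \cite{HKR}.

Let $f$ be an endomorphism of a finite local system $M$ on a $p$-finite space $B$. Over the free loop space $LB$, we can compose $f$ with the monodromy and take the trace. This gives a class $\theta_f\in E^0(LB)$. For $\gamma\in[T^m,B]=[T^n,LB]$, put $\Lambda_f(\gamma)=\theta_f(\gamma)$, and write $\Lambda=\Lambda_{\mathrm{id}}$. The construction commutes with pullback. In particular, at a constant map, $\Lambda$ is the dimension of the stalk.

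\begin{lemma}\label{Trace}
The module $\Gamma(B,M)$ is finite, and
$$\tr\big(f\,|\,\Gamma(B,M)\big)=\sum_{\gamma\in[T^m,B]}|\Map(T^m,B)_\gamma|\;\Lambda_f(\gamma).$$
\end{lemma}

\begin{proof}
Work $K(n)$-locally, and identify $V=\Gamma(B,M)$ with $\colim_BM$ by the norm. For any $N$,
$$\mathrm{Hom}(V,N)=\lim\nolimits_B(M^\vee\otimes N)\simeq(\lim\nolimits_BM^\vee)\otimes N.$$
Thus $V$ is dualizable.

There are families of maps $i_b:M_b\to V$ and $\rho_b:V\to M_b$. Naturality of the norm with respect to $i$ gives $\mathrm{id}_V=\int_Bi_b\rho_b$. By the construction of the norm, $\rho_ci_b$ is the integral of parallel transport over the space of paths from $b$ to $c$, as a family over $B\times B$. Traces commute with integrals, since they are formed by tensoring and composing. Cyclicity of the trace in local systems on $B$, followed by Fubini's theorem for $LB\to B$, gives
$$\tr(f\,|\,V)=\int_B\tr(i_bf_b\rho_b)=\int_B\tr(f_b\rho_bi_b)=\int_{LB}\theta_f.$$
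Now apply \eqref{Int}.
\end{proof}

\noindent Suppose that $M$ is defined on $BA$, with $A$ an elementary abelian $p$-group. Then $LBA=A\times BA$ and $[T^m,BA]=A^m$. We write tuples as $\gamma=(\gamma_0,\gamma')$, where $\gamma_0$ is the coordinate of the free loop and $\gamma'\in A^n$. The monodromy over $\{g\}\times BA$ is an automorphism of $M$, which we also call $g$. For a subgroup $H\leq A$, an element $g\in A$ and a class $y\in E^0(BH)$, the lemma becomes
\begin{equation}\label{Ab}
\tr\big(yg\,|\,\Gamma(BH,M)\big)=\frac1{|H|}\sum_{\gamma_0\in g+H}\ \sum_{\gamma'\in H^n}y(\gamma')\Lambda(\gamma_0,\gamma').
\end{equation}

\subsection{A Riemann--Hurwitz formula}
\noindent The coordinate $\gamma_0$ comes from a trace, while $\gamma'$ comes from the formal group. The next lemma relates the two. For the cochains on a finite $\Z/p$-complex it follows by counting cells, but we need it for arbitrary actions.

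\begin{lemma}\label{RH}
Let $N$ be a finite $E$-module with an action of $\Z/p=\langle g\rangle$. Then
$$p\dim N^{h\Z/p}=\dim N+(p^m-1)\tr(g\,|\,N).$$
\end{lemma}

\begin{proof}
Let $x$ be the Euler class of a faithful character of $\Z/p$, and write the $p$-series as $x\langle p\rangle(x)$. Put
$$R=E^0(B\Z/p)=E^0[[x]]/(x\langle p\rangle(x)),\qquad D=E^0[[x]]/(\langle p\rangle(x)).$$
The ring $D$ is free of rank $p^n-1$ over $E^0$, and $D/x=E^0/p$. Hence $D$ is regular local, and $D_{(x)}$ is a discrete valuation ring with residue field $\kappa=\Frac(E^0/p)$. We have $\cK\otimes R=\cK\times\Frac(D)$.

The $R$-module $P=\pi_\ast N^{h\Z/p}$ is finitely generated by Lemma \ref{Trace}. If $r_0,r_1$ are its dimensions over these two fields, then
\begin{equation}\label{Ranks}
\dim N^{h\Z/p}=r_0+(p^n-1)r_1.
\end{equation}
The transfer of $1$ is killed by $x$ and restricts to $p$, so it is $(p,0)\in\cK\times\Frac(D)$. Restriction and transfer therefore identify the first summand of $\cK\otimes P$ with the invariants in $\cK\otimes\pi_\ast N$.

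The ring $\mathcal{O}=E^0_{(p)}$ is a discrete valuation ring with uniformizer $p$. By Eisenstein's criterion, the only irreducible representations of $\Z/p$ over $\cK$ are the trivial one and the reduced regular one. Checking on these two gives
\begin{equation}\label{Rzero}
pr_0=\dim N+(p-1)\tr(g\,|\,N).
\end{equation}
By \eqref{Ranks} and \eqref{Rzero}, it remains to prove that $r_1=\tr(g\,|\,N)$.

Consider the homotopy fixed point spectral sequence
$$\mathcal{E}_2^s=H^s(\Z/p;\pi_\ast N)\Longrightarrow P,$$
with parity given by total degree. It is a spectral sequence of modules over $E^0[\bar x]/(p\bar x)$. Here $\bar x$ is the class of filtration $2$ detecting $x$, which acts on $\mathcal{E}_2$ as the periodicity operator. So $\mathcal{E}_2$ is a Noetherian module, and the ascending chain of boundaries stabilizes. The spectral sequence thus degenerates at a finite page and converges strongly \cite[Theorem 7.1]{Boardman}.

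For each page, let $h(\mathcal{E}_r)$ be the dimension over $\kappa(\bar x)$ of its localization at the prime ideal $(p)$. Equivalently,
$$h(\mathcal{E}_r)=\dim_\kappa\ \kappa\otimes(\mathcal{E}_r^s\oplus\mathcal{E}_r^{s+1})\qquad(s\gg0).$$
Localization is exact and the differentials are odd, so $h(\mathcal{E}_2)=h(\mathcal{E}_\infty)$. We compute both sides.

For a finitely generated $\mathcal{O}[\Z/p]$-module, consider the Herbrand difference $\operatorname{length}\hat H^0-\operatorname{length}\hat H^1$. It is additive and vanishes on modules of finite length, so it depends only on the associated representation over $\cK$. It is $1$ on the trivial representation and $0$ on the regular one, so it equals the trace of $g$. Applying this to $\mathcal{O}\otimes\pi_\ast N$ gives $h(\mathcal{E}_2)=\tr(g\,|\,N)$.

Let $P^s$ be the filtration of $P$. Since $\mathcal{E}_\infty$ is Noetherian, $\bar x:\mathcal{E}_\infty^s\to\mathcal{E}_\infty^{s+2}$ is bijective for large $s$. The filtration is complete and Hausdorff, so $x:P^s\to P^{s+2}$ is also bijective for large $s$. Then $P^s$ has no $x$-torsion, and so is a $D$-module. It contains $x^sP$, so it has rank $r_1$. Its localization at $(x)$ is free, whence
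$$r_1=\dim_\kappa\kappa\otimes(P^s/xP^s)=\dim_\kappa\kappa\otimes(P^s/P^{s+2})=h(\mathcal{E}_\infty).\qedhere$$
\end{proof}

\subsection{Averages over $\GL_{n+1}$}

\begin{lemma}\label{Average}
Let $A=\F_p^m$ and let $M$ be a finite local system on $BA$. Let $c$ be the average of $\Lambda(\gamma)$ over the ordered bases $\gamma$ of $A$. Then $(p-1)c\in\Z$.
\end{lemma}

\begin{proof}
Fix a hyperplane $H\subset A$. Call $\gamma\in A^m$ \emph{transverse} if some entry lies outside $H$, and \emph{special} if $\gamma_0\notin H$ and $\gamma'\in H^n$. We claim that for every subgroup $A'\leq A$,
\begin{equation}\label{Special}
\sum_{\gamma\in (A')^m\text{ transverse}}\Lambda(\gamma)=\frac{p^m-1}{p-1}\sum_{\gamma\in (A')^m\text{ special}}\Lambda(\gamma).
\end{equation}
Both sums are empty if $A'\leq H$. Otherwise write $A'=H'\times\langle g\rangle$ with $H'=A'\cap H$, and put $N=\Gamma(BH',M)$. Then $N^{h\langle g\rangle}=\Gamma(BA',M)$. By \eqref{Ab}, the two sides of \eqref{Special} are
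$$|H'|\big(p\dim N^{h\langle g\rangle}-\dim N\big)\quad\text{and}\quad|H'|\,\frac{p^m-1}{p-1}\sum_{i=1}^{p-1}\tr(g^i\,|\,N).$$
These agree by Lemma \ref{RH}.

By induction on $A'$, the identity \eqref{Special} remains true when both sums are restricted to tuples spanning $A'$. Take $A'=A$. Every basis is transverse, and the proportion of special bases is $\frac{p-1}{p^m-1}$. Therefore $c$ is also the average of $\Lambda$ over the special bases.

Let $b=|\GL_n(\F_p)|$ be the number of bases of $H$. Among the $C$-points $H^n$ of $\cK\otimes E^0(BH)$, the bases are the points of a direct factor $\mathcal{L}$. This factor is the generic fiber of the ring classifying full level $p$ structures on the Lubin--Tate formal group. That ring is regular local (\cite[Proposition 4.3]{Drinfeld}; see also \cite[\S7]{Strickland}). Hence $\mathcal{L}$ is a field, of degree $b$ over $\cK$.

Let $V$ be the corresponding summand of $\cK\otimes\pi_\ast\Gamma(BH,M)$, and choose $g\in A\smallsetminus H$. By linearity, \eqref{Ab} applies with $y$ the idempotent of $\mathcal{L}$. There are $(p-1)|H|b$ special bases, so
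$$(p-1)bc=\sum_{i=1}^{p-1}\tr_{\cK}(g^i\,|\,V)=p\dim_{\cK}V^g-\dim_{\cK}V.$$
Both $V$ and $V^g$ are vector spaces over $\mathcal{L}$, so the right side is divisible by $b$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Cong}]
We have $[T^m,B]=H^k(T^m;\F_p)\cong\bigwedge^k\F_p^m$. Each component of $\Map(T^m,B)$ has $\pi_i=H^{k-i}(T^m;\F_p)$, and
$$\sum_{i=1}^k(-1)^i\binom m{k-i}=-\binom n{k-1}.$$
So Lemma \ref{Trace} reads
$$p^{\binom n{k-1}}\dim\Gamma(B,M)=\dim M+\sum_O\sum_{\alpha\in O}\Lambda(\alpha).$$
Fix an orbit $O$ and let $A=\F_p^m$. The standard basis gives a map $T^m\to BA$. The induced map $H^\ast(BA;\F_p)\to H^\ast(T^m;\F_p)$ is the quotient by the Bocksteins of the classes of degree one, so it is surjective and $\GL_m(\F_p)$-equivariant. Choose $u:BA\to B$ restricting to an element of $O$. As $\gamma$ runs through the bases of $A$, the composite $u\gamma$ runs through $O$, taking each value equally often. The average of $\Lambda$ on $O$ is therefore the number $c$ of Lemma \ref{Average} for $u^\ast M$. Take $a_O=(p-1)c$.
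\end{proof}

\section{Construction of the local invariants}
\noindent We now let the height vary. Recall that $\ell=2$ for odd $p$ and $\ell=7$ for $p=2$.

\begin{definition}
Let $p$ be a prime. A connected space $X$ is \emph{$p$-regular} if:
\begin{itemize}
\item $\Gamma(X,M)$ is finite for every finite local system $M$, at every height $n\geq1$;
\item there is $e\in\Z_{(\ell)}$ such that, for each $a$ and all sufficiently large $j$, every finite local system $M$ at height $j!-1$ satisfies
$$\dim\Gamma(X,M)\equiv e\dim M\pmod{\ell^a}.$$
\end{itemize}
For $p=0$ we make the same definition using perfect complexes over $\Q$, with equality in place of congruence and $e\in\Z$. A general space is $p$-regular if it has finitely many components, each of which is $p$-regular.
\end{definition}

\noindent The bound on $j$ is required to be independent of $M$. Taking $M$ constant shows that $e_p(X)$ exists and equals $e$.

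\begin{proposition}\label{Local}
Let $p$ be a prime or $0$.
\begin{enumerate}
\item[(a)] The $p$-regular spaces are closed under homotopy pushouts, and $e_p$ satisfies (1) and (2) on them. In particular, finite complexes are $p$-regular, and $e_p$ is their Euler characteristic.
\item[(b)] The $p$-regular spaces are closed under fibrations, and $e_p$ satisfies (3) on them.
\item[(c)] If $q\neq p$ is prime and $k\geq2$, then $K(\Z/q,k)$ is $p$-regular with $e_p=1$.
\item[(d)] If $p$ is an odd prime, or if $p=2$ and $k\leq2$, then $K(\Z/p,k)$ is $p$-regular with $e_p=p^{(-1)^k}$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{Orbits}
Let $p$ and $k\geq1$ be as in (d), and fix $a\geq1$. If $m=j!$ with $j$ sufficiently large, then every nonzero orbit of $\GL_m(\F_p)$ on $\bigwedge^k\F_p^m$ has size divisible by $\ell^a$.
\end{lemma}

\begin{proof}
There is a nonzero representation $W$ of $\Z/\ell$ over $\F_p$ such that $\bigwedge^iW$ has no nonzero invariants for $1\leq i\leq k$. For odd $p$, take the sign representation. For $p=2$, take $\F_8$ with its action of $\F_8^\times$. A generator $\zeta$ has eigenvalues $\zeta,\zeta^2,\zeta^4$ on $W$ and $\zeta^3,\zeta^5,\zeta^6$ on $\bigwedge^2W$.

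Choose $b$ with $\ell^b\geq ka\ell^a$. For large $j$ we can write $\F_p^m=W^t$ with $\ell^b\mid t$. The $\ell$-group $G=(\Z/\ell)^t\rtimes\Z/\ell^b$ acts on $W^t$, with $\Z/\ell^b$ permuting the summands freely. It suffices to show that the $G$-orbit of any nonzero $\alpha\in\bigwedge^k(W^t)$ has at least $\ell^a$ elements.

Over $\overline{\F}_p$, decompose $\alpha$ into weight vectors for $(\Z/\ell)^t$, and regard the weights as elements of $\F_\ell^t$. By the choice of $W$, each weight that occurs has between $1$ and $k$ nonzero coordinates. Let $S\subseteq\{1,\dots,t\}$ be the union of their supports. It is nonempty.

If $|S|\geq ka$, the weights span a space of dimension at least $a$, so the orbit of $\alpha$ under $(\Z/\ell)^t$ has at least $\ell^a$ elements. Suppose $|S|<ka$. The stabilizer of $S$ in $\Z/\ell^b$ acts freely on $S$. So $S$, and hence $\alpha$, has at least $\ell^b/|S|\geq\ell^a$ translates.
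\end{proof}

\begin{proof}[Proof of Proposition \ref{Local}]
For (a), we may restrict to one component of the pushout. The stalks of a finite local system $M$ then all have the same dimension. The functor $\Gamma(-,M)$ takes the pushout to a pullback, and dimension is additive.

For (b), let $f:X\to B$ have $p$-regular base and fibers. Working one component at a time, we may assume that $X$ and $B$ are connected. Let $F$ be the fiber. If $M$ is a finite local system on $X$, then $f_\ast M$ is a finite local system on $B$ with stalk $\Gamma(F,M)$. For large $j$, independent of $M$,
$$\dim\Gamma(X,M)=\dim\Gamma(B,f_\ast M)\equiv e_p(B)\dim\Gamma(F,M)\equiv e_p(B)e_p(F)\dim M.$$
For $p=0$ these are equalities.

In (c) the space is simply connected and $q$ is invertible on $\pi_\ast M$. The Atiyah--Hirzebruch spectral sequence identifies the global sections with a stalk.

For (d), put $n=j!-1$. Modulo any fixed integer, $\binom n{k-1}$ is eventually congruent to $\binom{-1}{k-1}=(-1)^{k-1}$. Hence $p^{\binom n{k-1}}$ tends to $p^{(-1)^{k-1}}$ in $\Z_\ell^\times$. By Lemma \ref{Orbits}, the last term in Proposition \ref{Cong} tends to $0$ uniformly in $M$.
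\end{proof}

\begin{remark}
For odd $p$, it follows that $e_p$ satisfies (1), (2) and (3) on the class generated by $p$-finite spaces under pushouts and fibrations. So Yanovski's limit itself has the multiplicativity asked for in the introduction of \cite{Yanovski}; compare also \cite[Question 5.2]{Berman}.
\end{remark}

\begin{warning}
The existence of $e_p(X)$ does not imply that $X$ is $p$-regular. If $q\neq p$, then $e_p(B\Z/q)=1$, although $B\Z/q$ has a contractible cover of degree $q$. No single $e_p$ satisfies (3) on polyfinite spaces.
\end{warning}

\section{Construction of the global invariant}
\subsection{Combining the primes}
\noindent Call a connected space $X$ \emph{regular} if it is $p$-regular for $p=0$ and for all primes, $e_p(X)=e_0(X)$ for almost all $p$, and $\pi_1X$ is finitely generated. For such $X$, put
$$\psi(X)=e_0(X)\prod_p\frac{e_p(X)}{e_0(X)},$$
with $\psi(X)=0$ if $e_0(X)=0$. Proposition \ref{Local}(b) has two consequences:
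\begin{itemize}
\item if $F\to X\to B$ is a fiber sequence with $F$ and $B$ regular, then $X$ is regular and $\psi(X)=\psi(F)\psi(B)$;
\item a degree $d$ cover $X'$ of a regular space $X$ is regular, and $\psi(X')=d\psi(X)$, because every $e_p$ is multiplied by $d$.
\end{itemize}

\begin{definition}
A connected space $X$ is \emph{virtually regular} if it has a regular cover $X'$. If $d$ is the degree of the cover, put $\psi(X)=\psi(X')/d$. We extend the term to finite disjoint unions, and extend $\psi$ additively.
\end{definition}

\noindent Any two covers have a common cover, so $\psi$ is well defined. A connected space is virtually regular if and only if any given cover of it is, and $\psi$ is multiplied by the degree.

\begin{proposition}\label{Virtual}
The virtually regular spaces are closed under fibrations, and $\psi$ satisfies (3) on them.
\end{proposition}

\noindent The essential case is the following one, and it explains the shape of the formula for $\psi$. Covers remove part of a finite group. What is left is abelian, and each $e_p$ detects one of its Sylow subgroups.

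\begin{lemma}\label{Gerbe}
Let $BG\to Y\to B$ be a fiber sequence, with $G$ a finite group and $B$ connected and virtually regular. Then $Y$ is virtually regular and $\psi(Y)=\psi(B)/|G|$.
\end{lemma}

\begin{proof}
We induct on $|G|$. After pulling back to a cover, we may assume that $B$ is regular. Note that $\pi_1Y$ is finitely generated.

Suppose first that $G$ has nontrivial image in some finite quotient of $\pi_1Y$. Let $Y'$ be the cover given by the kernel, and let $G'\subsetneq G$ be the preimage of the kernel. Let $B'$ be the cover of $B$ given by the image of $\pi_1Y'$, and let $d$ be its degree. There is a fiber sequence $BG'\to Y'\to B'$, and $Y'\to Y$ has degree $d[G:G']$. By induction $Y'$ is virtually regular with $\psi(Y')=d\psi(B)/|G'|$, and the claim follows.

Otherwise $G$ has trivial image in every finite quotient of $\pi_1Y$, and hence in every residually finite quotient. The action of $\pi_1Y$ on the fundamental group of the fiber is a homomorphism $\pi_1Y\to\mathrm{Aut}(G)$ which restricts to conjugation on $G$. Therefore $G$ is abelian.

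Let $p$ be a prime or $0$, and let $M$ be a finite local system on $Y$. The image of $\pi_1Y$ in $\mathrm{Aut}(\pi_\ast M)$ is residually finite. For prime $p$, this is because a finitely generated $E^0$-module has a profinite automorphism group. For $p=0$, it is Malcev's theorem on finitely generated linear groups. So $G$ acts trivially on $\pi_\ast M$.

Write $G=G_p\times G'$, where $G_p$ is the Sylow $p$-subgroup and $G_0=1$. The order of $G'$ is invertible on $\pi_\ast M$, so $\Gamma(BG',M)$ is a stalk of $M$. Pushing $M|_{BG}$ forward to $BG_p$ thus gives a finite local system of dimension $\dim M$. By Proposition \ref{Local}(b) and (d), $BG_p$ is $p$-regular with $e_p=1/|G_p|$. Hence $\Gamma(BG,M)$ is finite, and
$$\dim\Gamma(BG,M)\equiv\dim M/|G_p|$$
for large $j$, uniformly in $M$, with equality when $p=0$.

Now push $M$ forward to $B$, as in the proof of Proposition \ref{Local}(b). We find that $Y$ is $p$-regular, with $e_p(Y)=e_p(B)/|G_p|$. So $Y$ is regular, and
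$$\psi(Y)=\psi(B)\prod_p\frac1{|G_p|}=\frac{\psi(B)}{|G|}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{Virtual}]
Let $F\to X\to B$ have virtually regular fiber and base. We may assume that $X$ and $B$ are connected. The components of $F$ are then all equivalent. If there are $d$ of them, then $X$ fibers over a degree $d$ cover of $B$, with fiber one of these components. So we may also assume that $F$ is connected.

Since $\pi_1F$ is finitely generated, it has a characteristic subgroup $N$ of finite index whose cover $F_N$ is regular. Put $G=\pi_1F/N$. The map $F\to BG$ is obtained by dividing the fundamental groupoid by characteristic subgroups, so it is functorial for equivalences. Applying it fiberwise gives a factorization $X\to Y\to B$, where the first map has fiber $F_N$ and the second has fiber $BG$.

By Lemma \ref{Gerbe}, $Y$ has a regular cover. The pullback of this cover to $X$ is regular, since it has regular base and fiber. Hence $X$ is virtually regular, and
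$$\psi(X)=\psi(F_N)\psi(Y)=|G|\psi(F)\cdot\frac{\psi(B)}{|G|}.\qedhere$$
\end{proof}

\subsection{The prime $2$}
\noindent Write $K_k=K(\Z/2,k)$. The only building blocks not yet treated are the $K_k$ with $k\geq3$. We will show that they can be split off canonically.

Recall that $Y$ is reduced if $\Map_\ast(\Sigma K_1,Y)\simeq\ast$ at every basepoint. Equivalently, the component of the constant map in $\Map_\ast(K_1,Y)$ is contractible. Reduced spaces are closed under fibrations, because $\Map_\ast(\Sigma K_1,-)$ preserves fiber sequences. They include all $1$-types, and $K(\Z/q,k)$ for odd $q$. They also include the finite complexes, by Miller's theorem \cite{Miller} that $\Map_\ast(K_1,Y)\simeq\ast$ for finite $Y$.

We use Zabrodsky's lemma in the following form \cite{Dwyer}. Let $F\to X\to B$ be a fiber sequence of connected spaces, and let $Y$ be a connected space such that the constant component of $\Map_\ast(F,Y)$ is contractible. Then
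\begin{equation}\label{Zab}
\Map(B,Y)\xrightarrow{\ \simeq\ }\{f\in\Map(X,Y): f|_F\text{ is nullhomotopic}\}.
\end{equation}
Indeed, $\Map(X,Y)=\lim_{b\in B}\Map(F_b,Y)$, and the constant maps identify $Y$ with the null component of each term.

\begin{lemma}\label{Null}
If $Y$ is reduced and $K$ is simply connected and $2$-finite, then $\Map_\ast(K,Y)\simeq\ast$.
\end{lemma}

\begin{proof}
For $K=K_k$ with $k\geq2$, apply \eqref{Zab} inductively to $K_{k-1}\to\ast\to K_k$. For general noncontractible $K$, map its lowest nonzero homotopy group onto $\Z/2$. This gives a fiber sequence $K'\to K\to K_k$ with $k\geq2$, in which $K'$ is simply connected and $2$-finite. Apply \eqref{Zab} and induct on $\prod_i|\pi_iK|$.
\end{proof}

\begin{definition}\label{Adm}
A connected space $X$ is \emph{admissible} if there is a fiber sequence $K\to X\to Y$, with $K$ simply connected and $2$-finite, and $Y$ connected, reduced and virtually regular. Put $\chi(X)=|K|\,\psi(Y)$. We extend the term to finite disjoint unions, and extend $\chi$ additively.
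\end{definition}

\noindent By Lemma \ref{Null} and \eqref{Zab}, $\Map(Y,Z)\simeq\Map(X,Z)$ for every reduced $Z$. Thus $X\to Y$ is the initial map from $X$ to a reduced space. In particular it is unique and functorial, and $\chi$ is well defined. For a connected admissible $X$ we note:
\begin{itemize}
\item a degree $d$ cover $X'$ of $X$ is pulled back from $Y$, so it is admissible and $\chi(X')=d\chi(X)$;
\item if $X'\to X$ has simply connected $2$-finite fiber $K'$, then $X'$ is admissible and $\chi(X')=|K'|\chi(X)$.
\end{itemize}

\begin{proposition}\label{Global}
The admissible spaces are closed under fibrations, and $\chi$ satisfies (3) on them.
\end{proposition}

\begin{proof}
By the first observation, we can reduce as before to fiber sequences $F\to X\to B$ of connected spaces. Call a connected admissible space $B$ \emph{good} if, whenever $F$ is connected and admissible, $X$ is admissible and $\chi(X)=\chi(F)\chi(B)$.

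If $B_1\to B\to B_2$ is a fiber sequence with $B_1$ and $B_2$ good, then $B$ is good. Indeed, $\chi(B)=\chi(B_1)\chi(B_2)$, and the fiber of $X\to B_2$ is the total space of a fibration over $B_1$ with fiber $F$. Using Definition \ref{Adm} and the fiber sequences in the proof of Lemma \ref{Null}, it therefore suffices to treat two kinds of base: reduced virtually regular spaces, and the $K_k$ with $k\geq2$.

We may also assume that $F$ is reduced and virtually regular. To see this, apply the functorial map of Definition \ref{Adm} to each fiber. This gives $X\to X_1\to B$, where $X_1\to B$ has a fiber of that kind, and the second observation applies to $X\to X_1$.

If $B$ is reduced and virtually regular, then so is $X$. In this case $\chi=\psi$ on all three spaces, and Proposition \ref{Virtual} gives the result.

Now let $B=K_k$, and consider the fiber sequence
$$K_{k-1}\xrightarrow{\ \partial\ }F\to X.$$
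Suppose that $\partial$ is nullhomotopic, which by Lemma \ref{Null} is automatic for $k\geq3$. By \eqref{Zab}, the identity of $F$ extends to a map $X\to F$. Then $X\simeq K_k\times F$, which is admissible with $\chi(X)=|K_k|\chi(F)$.

In the remaining case, $k=2$ and $\partial$ is essential. By Proposition \ref{Local}, $K_2$ is regular with $\psi(K_2)=2=\chi(K_2)$. So $X$ is virtually regular with $\psi(X)=2\psi(F)$, and it suffices to show that $X$ is reduced. For $i\geq1$ there is an exact sequence of pointed homotopy classes
$$0=[\Sigma^iK_1,F]\to[\Sigma^iK_1,X]\to[\Sigma^iK_1,K_2]\to[\Sigma^{i-1}K_1,F].$$
The third term vanishes for $i\geq2$. For $i=1$ it is $\Z/2$, and its generator maps to the essential class $\partial$. Hence $[\Sigma^iK_1,X]=0$ for all $i\geq1$, as required.
\end{proof}

\subsection{The main theorems}

\begin{proof}[Proof of Theorems \ref{Thm1} and \ref{Thm2}]
A connected finite complex is reduced and regular, and all of its $e_p$ equal its Euler characteristic. So finite complexes are admissible, and on them $\chi$ is the Euler characteristic. The following spaces are also admissible:
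\begin{itemize}
\item $BG$ for a finite group $G$, since it is reduced and has a contractible cover;
\item $K(\Z/q,k)$ for an odd prime $q$ and $k\geq2$, since it is reduced and regular;
\item $K(\Z/2,k)$ for $k\geq2$, by taking $Y=\ast$.
\end{itemize}
Every $\pi$-finite space is built from these and from finite sets by fibrations. By Proposition \ref{Global}, every polyfinite space is admissible, and $\chi$ satisfies (1) and (3). Theorem \ref{Thm2} now follows from Definition \ref{Adm}, the universal property noted after it, and the definition of $\psi$.

Any function satisfying (1) and (3) is the homotopy cardinality on $\pi$-finite spaces. This follows by induction on the top nonzero homotopy degree, using $\Omega X\to\ast\to X$. Given two extensions as in Theorem \ref{Thm1}, consider the polyfinite spaces on each of whose components they agree. This class contains the finite and the $\pi$-finite spaces and is closed under fibrations, which proves uniqueness.

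Finally, suppose $\Pi$ has a finite index subgroup with a finite classifying space. Then it has a normal such subgroup $\Pi_0$. The fiber sequence $B\Pi_0\to B\Pi\to B(\Pi/\Pi_0)$ shows that $B\Pi$ is polyfinite and that $\chi(B\Pi)=\chi(B\Pi_0)/[\Pi:\Pi_0]$, which is Wall's definition.
\end{proof}

\begin{remark}
The failure of (2) can be read from the product formula. For $K(\Z/2,2)\vee K(\Z/3,2)$, the vector $(e_0,e_2,e_3)$ is
$$(1,2,1)+(1,1,3)-(1,1,1)=(1,2,3).$$
Each coordinate is additive, but $\chi$ is not a linear function of the coordinates.
\end{remark}

\section{Questions}
\noindent The only reason to treat the prime $2$ separately is the restriction $k\leq2$ in Lemma \ref{Orbits}. If $\ell=2^r-1$ is a Mersenne prime, the same proof with $W=\F_{2^r}$ works for all $k<r$.

\begin{question}
Is the homotopy cardinality of every $2$-finite space determined by its Morava K-theory Euler characteristics?
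\end{question}

\noindent The counterexamples in Remark \ref{Sharp} involving fibers and bases both come from a circle, whose Euler characteristic is zero. This leaves room for two enlargements of the polyfinite spaces.

\begin{question}
Does $\chi$ extend multiplicatively if we also allow passage from $F$ and $X$ to $B$, for fiber sequences $F\to X\to B$ with $B$ connected and $\chi(F)\neq0$?
\end{question}

\begin{question}
Does $\chi$ extend multiplicatively to a class containing the iterated loop spaces of all simply connected, rationally contractible finite complexes? This would assign a consistent value to the divergent products $\prod_i|\pi_iX|^{(-1)^i}$ for these spaces.
\end{question}

\end{document}
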